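\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\subjclass{Primary: 35K65; Secondary: 35B65, 35K25, 76A20, 76D27.}
\keywords{Thin-film equation, Hele-Shaw cell, Lyapunov functional, gradient estimate, contact angle.}

\begin{document}

\title[The Hele-Shaw thin-film equation]{Global solutions with continuous slope of the Hele-Shaw thin-film equation in one dimension}
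\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equation $h_t+(hh_{xxx})_x=0$ has, for every nonnegative periodic datum of finite energy, a global weak solution whose slope is H\"older continuous in space and time for $t>0$. The solution is of class $C^{1,1/4}$ and has zero contact angle at every positive time, with bounds that depend only on the time and the mass. We also show that a positive solution cannot pinch off in a corner or a cusp. The proofs rest on a new Lyapunov functional of third order, and on a second-order flow which lifts the solution away from zero while almost preserving the monotonicity of this functional.
\end{abstract}

\maketitle

\section{Introduction}
Let $\T=\R/\mathbb{Z}$. We study in $(0,\infty)\times\T$ the thin-film equation with linear mobility
\begin{equation}\label{eq:tfe}\tag{TFE}
h_t+(h\,h_{xxx})_x=0,\qquad h\geq 0,
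\end{equation}
with initial datum
\begin{equation}\label{eq:id}\tag{ID}
h|_{t=0}=h_0 .
\end{equation}
The unknown $h$ is the thickness of a thin neck of fluid driven by surface tension in a Hele-Shaw cell, see \cite{CDGKSZ}. The equation is the case $n=1$ of the family $h_t+(h^nh_{xxx})_x=0$. It degenerates where $h=0$, and it has no comparison principle.

Positive solutions conserve the mass $\int h\,dx$ and satisfy the energy identity
\begin{equation}\label{eq:energy}
\frac{d}{dt}\int\frac{h_x^2}{2}\,dx+\int h\,h_{xxx}^2\,dx=0 .
\end{equation}
From \eqref{eq:energy}, Bernis and Friedman \cite{BF} constructed global nonnegative weak solutions which are $\frac12$-H\"older continuous in space. There is also a family of entropy identities \cite{BBDK,BBD,BP}. We will need only its endpoint, namely
\begin{equation}\label{eq:entropy}
\frac{d}{dt}\int\sqrt h\,dx=-\frac14\int h^{-\frac12}h_xh_{xxx}\,dx
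=\frac14\int h^{-\frac12}\Big(h_{xx}-\frac{h_x^2}{2h}\Big)^2dx\geq0 .
\end{equation}
Using the entropy dissipation, Beretta, Bertsch and Dal Passo \cite{BBD} and Bertozzi and Pugh \cite{BP} obtained solutions with $h(t)\in C^1(\T)$ for \emph{almost every} $t$. The dissipation is only integrable in time. It therefore says nothing at a given instant, such as the one at which a neck breaks or two droplets merge.

An estimate valid at every time was found by Laugesen \cite{La}, who showed that $\int h^{-1/2}h_x^2\,dx$ decreases along \eqref{eq:tfe}. This still allows cusps $h\sim|x|^{\lambda}$ with $\frac23<\lambda<1$. To our knowledge, it has remained open whether the slope stays bounded for large data, even for a smooth positive solution approaching its first zero. Our main result shows that the slope is bounded and continuous. Set
\begin{equation}\label{eq:F}
\F(h):=\int_{\{h>0\}}\Big(h^2h_{xxx}^2+h_x^2h_{xx}^2+\frac{h_x^6}{h^2}\Big)\,dx .
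\end{equation}
Weak solutions are defined in Section \ref{sec:weak}.

\begin{theorem}\label{teo:main}
Let $h_0\in H^1(\T)$ be nonnegative, with mass $M>0$. There exists a global weak solution of \eqref{eq:tfe}-\eqref{eq:id} such that, for every $t>0$, $h(t)\in C^{1,\frac14}(\T)\cap H^3_{\rm loc}(\{h(t)>0\})$ and
\begin{gather}
\F(h(t))+[h_x(t)]_{\frac14}^4\leq B(t),\qquad |h_x(t,x)|^5\leq B(t)\,h(t,x),\label{eq:main1}\\
\|h_x(t)\|_{\infty}\leq C\big(M^{\frac35}t^{-\frac25}+M\big).\label{eq:main2}
\end{gather}
Here $B(t):=C(M^{\frac{11}5}t^{-\frac95}+M^4)$ and $C$ is an absolute constant. Moreover, on $[t_0,\infty)\times\T$ with $t_0>0$, the functions $h$ and $h_x$ are H\"older continuous in time with exponents $\frac5{11}$ and $\frac1{11}$, respectively.
\end{theorem}

\begin{remark}\mbox{}
\begin{itemize}
\item[i)] There is no smallness assumption and no condition on the zero set of $h_0$. By \eqref{eq:main1}, the slope vanishes at every zero of $h$ at every positive time.
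\item[ii)] For small $t$, the powers of $M$ and $t$ in \eqref{eq:main1} and \eqref{eq:main2} are those of the source-type solution $\frac1{120t}(a^2t^{2/5}-x^2)_+^2$ of \cite{SH}. We do not claim that the H\"older exponents are optimal.
\item[iii)] The conclusion cannot hold for all weak solutions, see Remark \ref{rem:weak}. We do not know whether our solution coincides with those constructed in \cite{BBD,BP}.
\end{itemize}
\end{remark}

The heart of the proof is an a priori estimate. For a smooth positive function $h$ on $\T$ we put
\begin{equation}\label{eq:E}
\begin{gathered}
g:=h^{\frac59},\qquad p:=g_x,\qquad y:=g\,p_x,\qquad z:=g\,y_x,\\
\E(h):=\int g^{\frac65}\big(z^2-y^3-2p^2y^2+4p^6\big)\,dx .
\end{gathered}
\end{equation}

\begin{theorem}\label{teo:lyap}
There are absolute constants $c,C>0$ such that $c\,\F(h)\leq\E(h)\leq C\F(h)$ for all smooth positive $h$. Every smooth positive solution of \eqref{eq:tfe} satisfies
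\begin{equation}\label{eq:lyap}
\frac{d}{dt}\E(h)+c\int\frac{h_x^{10}}{h^5}\,dx\leq0 .
\end{equation}
\end{theorem}

No lower bound on $h$ enters Theorem \ref{teo:lyap}. It therefore applies up to a possible pinch-off, which must be tangential.

\begin{corollary}\label{cor:pinch}
Let $h$ be a smooth positive solution of \eqref{eq:tfe} on $[0,T)\times\T$, with $T<\infty$. Then $h$ and $h_x$ extend continuously to $t=T$, and $h(T)\in C^{1,\frac14}(\T)$. If $h(T,x_0)=0$, then for some $K$ depending on $h(0)$,
\[
h(t,x)\leq K\big(|x-x_0|^{\frac54}+(T-t)^{\frac5{11}}\big).
\]
\end{corollary}

We prove Theorem \ref{teo:lyap} by writing the dissipation of $\E$ as a sum of squares, up to exact derivatives. This way of finding Lyapunov functionals follows Bernis \cite{Be}, Laugesen \cite{La} and the systematic method of J\"ungel and Matthes \cite{JM}.

A separate argument is needed to continue the solution past its zeros. The usual approximations change the mobility near $h=0$, and Theorem \ref{teo:lyap} does not apply to them. We keep the equation unchanged instead. Each time the minimum of $h$ falls to a small level $\delta$, we stop the clock and raise the minimum to $2\delta$ by a second-order parabolic flow. A second integral inequality shows that this flow hardly increases $\E$. The flow also produces entropy at a rate of order $\log(1/\delta)$, so it can be used only for a short total time. Second-order terms were added to the thin-film equation, for modelling reasons, in \cite{BP0}.

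We close with some related work. Solutions of \eqref{eq:tfe} that are close to a stationary or a self-similar profile are smooth up to the contact line, see \cite{GKO,Gn}. Large-time behaviour is studied in \cite{BP,CT}, and weighted Dirichlet energies also in \cite{CU}. Numerical and asymptotic evidence for pinch-off without forcing is given in \cite{ABB}, and pinch-off in finite or infinite time under an applied pressure is proved in \cite{CENV}. For other mobilities, recent preprints obtain finite-time rupture for $0<n<1$ \cite{Ru} and preservation of positivity for $n\geq\frac{87}{38}$ \cite{Po}. In two space dimensions, H\"older continuity of $h$ itself was proved only recently, for a range of exponents $n<3$ \cite{CFM}.

\subsection*{Notations}
Integrals without a domain are over $\T$. We write $\|\cdot\|_q$ for the norm of $L^q(\T)$ and $[\,\cdot\,]_{\alpha}$ for the H\"older seminorm of order $\alpha$ on $\T$. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line. Decimal numbers are exact unless they end with dots.

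\subsection*{Organization of the paper}
Section \ref{sec:lyap} contains the proof of Theorem \ref{teo:lyap}. Weak solutions are defined in Section \ref{sec:weak}, and the approximate solutions are built in Section \ref{sec:app}. In Section \ref{sec:proof} we pass to the limit. The integrations by parts are listed in Appendix \ref{app}.

\section{The third-order Lyapunov functional}\label{sec:lyap}
In this section $h$ is smooth and positive. With $g$ as in \eqref{eq:E}, we use the variable $\tau$ given by $d\tau=dx/g$, and we write $U':=gU_x$ for the derivative in $\tau$. Then
\[
p=(\log g)',\qquad y=p',\qquad z=y',
\]
and we name the next three derivatives $w:=z'$, $v:=w'$ and $r:=v'$. For $a\in\R$ let $D_aU:=U'+apU$. Then
\begin{equation}\label{eq:rules}
(g^aU)_x=g^{a-1}D_aU,\qquad \int g^aD_aU\,d\tau=0 .
\end{equation}
Applying the first rule repeatedly to $h=g^{9/5}$ gives
\begin{equation}\label{eq:der}
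\begin{aligned}
h_x&=\tfrac95\,g^{\frac45}p,& h_{xx}&=\tfrac95\,g^{-\frac15}(y+0.8p^2),\\
h_{xxx}&=\tfrac95\,g^{-\frac65}(z+1.4py-0.16p^3),& (hh_{xxx})_x&=\tfrac95\,g^{-\frac25}N,
\end{aligned}
\end{equation}
where
\begin{equation}\label{eq:N}
N:=w+2pz+1.4y^2+0.36p^2y-0.096p^4 .
\end{equation}
We set $m:=\frac{11}5$ and $F:=z^2-y^3-2p^2y^2+4p^6$, so that $\E=\int g^mF\,d\tau$. We first check that $\E$ is coercive.

\begin{lemma}\label{lem:coercive}
The three quantities $\E(h)$, $\F(h)$ and $\int g^m(z^2+p^2y^2+p^6)\,d\tau$ are comparable, with absolute constants.
\end{lemma}
\begin{proof}
We have the identity
\[
F+D_m(py^2+p^3y)=\big(z+py+\tfrac12p^3\big)^2+2.2\,p^2y^2+1.2\,p^4y+3.75\,p^6 .
\]
The right-hand side is a positive definite quadratic form in $(z,py,p^3)$. By \eqref{eq:rules}, the first and the third quantity are thus comparable. By \eqref{eq:der}, the vector $(hh_{xxx},h_xh_{xx},h_x^3/h)$ is the image of $g^{3/5}(z,py,p^3)$ under a constant invertible triangular matrix. Since $g^{6/5}dx=g^md\tau$, the second and the third are comparable as well.
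\end{proof}

\begin{lemma}\label{lem:pointwise}
If $M=\int h\,dx$, then
\begin{equation}\label{eq:pointwise}
[h_x]_{\frac14}^4\leq C\E(h),\qquad |h_x|^5\leq C\E(h)\,h,\qquad \|h\|_\infty\leq C\big(M+\E(h)^{\frac19}M^{\frac59}\big).
\end{equation}
\end{lemma}
\begin{proof}
The derivative of $h_x|h_x|$ has $L^2$ norm at most $2\F^{1/2}$. The first bound follows from this and from the inequality $|a-b|^2\leq2\big|a|a|-b|b|\big|$. Next, $h_x^5/h$ vanishes somewhere, and its derivative
\[
\Big(\frac{h_x^5}{h}\Big)_x=5\,(h_xh_{xx})\,\frac{h_x^3}{h}-\frac{h_x^6}{h^2}
\]
has $L^1$ norm at most $C\F$. This gives the second bound, and hence $|(h^{9/5})_x|\leq C\E^{1/5}h$. Integrating from a point where $h=M$, we get the third.
\end{proof}

The next formula will be applied to two different flows.

\begin{lemma}\label{lem:variation}
Let $h=h(s,x)$ be smooth and positive, and let $\psi:=\partial_s\log g=\frac59h_s/h$. Then
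\begin{equation}\label{eq:variation}
\frac{d}{ds}\E(h)=-2\int g^m\psi\,W\,d\tau,
\end{equation}
where
\begin{equation}\label{eq:W}
\begin{aligned}
W:={}&r+5.6\,pv+10.6\,yw+3.6\,z^2+12.12\,p^2w+32.72\,pyz+7.4\,y^3\\
&+12.608\,p^3z+22.76\,p^2y^2+65.28\,p^4y+12\,p^6 .
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
Derivatives in $s$ are taken at fixed $x$, so that $\partial_s(U')=(\partial_sU)'+\psi U'$. Hence
\[
\partial_sp=\psi'+\psi p,\qquad \partial_sy=(\partial_sp)'+\psi y,\qquad \partial_sz=(\partial_sy)'+\psi z .
\]
Since $\E=\int g^{m-1}F\,dx$, we have
\[
\frac{d}{ds}\E=\int g^m\big((m-1)\psi F+F_p\,\partial_sp+F_y\,\partial_sy+F_z\,\partial_sz\big)\,d\tau .
\]
Three integrations by parts, using \eqref{eq:rules}, turn this into
\[
\int g^m\psi\,\big((m-1)F+zU_2+yU_1-D_{m-1}U_0\big)\,d\tau,
\]
where $U_2:=F_z=2z$ and
\begin{align*}
U_1&:=F_y-D_mU_2=-2w-4.4pz-3y^2-4p^2y,\\
U_0&:=F_p-D_mU_1=2v+8.8pw+10.4yz+13.68p^2z+10.6py^2+8.8p^3y+24p^5 .
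\end{align*}
Expanding the bracket gives $-2W$.
\end{proof}

We come to the main inequality.

\begin{proposition}\label{prop:sos}
Let $\D:=\int(v^2+p^{10})\,d\tau$. Then $-\int NW\,d\tau\geq c\,\D$.
\end{proposition}
\begin{proof}
Define
\begin{equation}\label{eq:squares}
\begin{aligned}
\Sigma_0&:=v+1.4\,pw+6.1\,yz+2.81\,p^2z-0.335\,py^2+2.67\,p^3y+0.8\,p^5,\\
\Sigma_1&:=-1.54\,pw+3.5\,yz-1.54\,p^2z+1.8\,py^2+11.5\,p^3y+0.49\,p^5 .
\end{aligned}
\end{equation}
Let $K_0,\dots,K_{11}$ be the integrals in $d\tau$ of the monomials in the table below. The integrations by parts of Appendix \ref{app:ten} give
\[
-\int NW\,d\tau=\sum_ia_iK_i,\qquad \int(\Sigma_0^2+\Sigma_1^2)\,d\tau=\sum_ib_iK_i,
\]
with the following coefficients.
\[
\begin{array}{c|c|r|r|r}
i&\text{monomial}&a_i&b_i&a_i-b_i\\ \hline
0&v^2&1&1&0\\
1&yw^2&-13.6&-13.6&0\\
2&p^2w^2&-1.28&-1.2884&0.0084\\
3&pz^3&1.8&1.8&0\\
4&y^2z^2&49.32&49.25&0.07\\
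5&p^2yz^2&57.624&57.5992&0.0248\\
6&p^4z^2&46.4432&46.2117&0.2315\\
7&y^5&-13.38&-13.37925&-0.00075\\
8&p^2y^4&-244.832&-246.071075&1.239075\\
9&p^4y^3&68.472&68.6346&-0.1626\\
10&p^6y^2&121.411584&119.6993&1.712284\\
11&p^{10}&1.152&0.8801&0.2719
\end{array}
\]
Only $K_5$, $K_7$ and $K_9$ appear in the difference without a sign. Since $K_7=-4\int py^3z\,d\tau$, Young's inequality gives
\[
|K_5|\leq\tfrac12(K_4+K_6),\qquad |K_7|\leq2(K_4+K_8),\qquad |K_9|\leq\tfrac12(K_8+K_{10}).
\]
Therefore
\[
-\int NW\,d\tau\geq\int\Sigma_0^2\,d\tau+0.008\,(K_2+K_4+K_6+K_8+K_{10}+K_{11}).
\]
The six terms in the last bracket are the integrals of the squares of the six monomials in $\Sigma_0-v$. Hence the right-hand side also controls $\int v^2\,d\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:lyap}]
The first statement is part of Lemma \ref{lem:coercive}. For a solution of \eqref{eq:tfe}, formula \eqref{eq:der} gives $\psi=-g^{-m}N$. By Lemma \ref{lem:variation} and Proposition \ref{prop:sos},
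\begin{equation}\label{eq:diss}
\frac{d}{dt}\E=2\int NW\,d\tau\leq-c\,\D .
\end{equation}
Finally, $p^{10}d\tau=(\frac59)^{10}h^{-5}h_x^{10}\,dx$.
\end{proof}

The smoothing effect in Theorem \ref{teo:main} comes from the following consequence.

\begin{corollary}\label{cor:ode}
Let $M>0$ and let $h$ be a smooth positive solution of \eqref{eq:tfe} with mass at most $2M$. At every time at which $\E(h)\geq M^4$,
\[
\frac{d}{dt}\E(h)\leq-c\,M^{-\frac{11}9}\,\E(h)^{\frac{14}9}.
\]
\end{corollary}
\begin{proof}
The Gagliardo--Nirenberg inequalities \cite{Ni} and Young's inequality give
\[
\int_\R\big(|u'|^5+|u''|^{\frac{10}3}\big)\leq C\int_\R\big(|u''''|^2+u^{10}\big),\qquad u\in C_c^\infty(\R).
\]
The same bound holds over one period for periodic functions, with a constant independent of the period. To see this, cut off the function outside $k$ periods, divide by $k$, and let $k\to\infty$. We apply the bound to $p$ as a function of $\tau$. By H\"older's inequality and $g^{5m/2}d\tau=h^{5/2}dx$,
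\[
\E\leq C\,\D^{\frac35}\Big(\int h^{\frac52}dx\Big)^{\frac25}\leq C\,\D^{\frac35}\,\|h\|_\infty^{\frac35}\,M^{\frac25}.
\]
If $\E\geq M^4$, then $\|h\|_\infty\leq C\E^{1/9}M^{5/9}$ by \eqref{eq:pointwise}. Thus $\D\geq cM^{-11/9}\E^{14/9}$, and we conclude by \eqref{eq:diss}.
\end{proof}

\section{Nonnegative weak solutions}\label{sec:weak}
We use the weak formulation of \cite{BF}, in which the flux is integrated over the positivity set.

\begin{definition}\label{def:weak}
A continuous function $h\geq0$ on $[0,\infty)\times\T$ is a global weak solution of \eqref{eq:tfe}-\eqref{eq:id} if, with $P:=\{(t,x):t>0,\ h(t,x)>0\}$, it has the following properties.
\begin{itemize}
\item[$(1)$] Integrability: $h(t)\in H^1(\T)$ for all $t\geq 0$, and $h_{xxx}\in L^2_{\rm loc}(P)$.
\item[$(2)$] Energy inequality: for all $T>0$,
\[
\frac12\|h_x(T)\|_2^2+\iint_{P\cap\{t<T\}}h\,h_{xxx}^2\,dxdt\leq\frac12\|\partial_xh_0\|_2^2 .
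\]
\item[$(3)$] Equation: for all $\varphi\in C_c^\infty((0,\infty)\times\T)$,
\[
\iint h\,\varphi_t\,dxdt+\iint_Ph\,h_{xxx}\,\varphi_x\,dxdt=0 .
\]
\item[$(4)$] Initial datum: $h(0)=h_0$.
\end{itemize}
\end{definition}

\begin{remark}\label{rem:weak}
The definition does not prescribe a contact angle. For instance, the droplet $(a^2-x^2)_+$ with $0<a<\frac12$ is a stationary weak solution with two corners. For this datum, Theorem \ref{teo:main} provides a different solution, in which the corners disappear at once. Non-uniqueness in this class is well known, see \cite{BBD}.
\end{remark}

Continuity in time will always be derived from the following lemma.

\begin{lemma}\label{lem:interp}
Let $d=U_x+R$ on $\T$ and let $0<\ell\leq1$. Then
\begin{equation}\label{eq:int1}
\|d\|_\infty\leq C\big(\ell^{\frac12}\|d_x\|_2+\ell^{-\frac32}\|U\|_2+\ell^{-1}\|R\|_1\big).
\end{equation}
If $R=0$, we also have
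\begin{equation}\label{eq:int2}
\|d\|_\infty+\ell\,\|d_x\|_\infty\leq C\big(\ell^{\frac54}[d_x]_{\frac14}+\ell^{-\frac32}\|U\|_2\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $\chi_\ell$ be an even mollifier at scale $\ell$, and write
\[
d=(d-\chi_\ell*d)+(\partial_x\chi_\ell)*U+\chi_\ell*R .
\]
The first term and its derivative are bounded by means of the regularity of $d$; in \eqref{eq:int2} we use that $\chi_\ell$ has zero first moment. The other terms are bounded by H\"older's inequality.
\end{proof}

\section{The approximating scheme}\label{sec:app}
For $0<\e<1$ we consider, in an auxiliary time $s$, the lifting flow
\begin{equation}\label{eq:lift}\tag{L}
h_s=h^{\frac1{12}}h_{xx}+\e\,h^{-\frac1{12}} .
\end{equation}
We use two classical existence results.

\begin{theorem}\label{teo:classical}
Let the initial datum be smooth and positive on $\T$.
\begin{itemize}
\item[i)] The equation \eqref{eq:tfe} has a unique maximal smooth positive solution, defined on an interval $[0,T^*)$. If $T^*<\infty$, then $\liminf_{t\to T^*}\min h(t)=0$.
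\item[ii)] The equation \eqref{eq:lift} has a global smooth positive solution. Its minimum is increasing in $s$ and tends to infinity.
\end{itemize}
\end{theorem}

For i) see \cite{BF,BP}. For ii), comparison with the solutions that are constant in $x$ gives positive upper and lower bounds on finite time intervals, as well as the statement on the minimum. Then $h^{11/12}$ solves a uniformly parabolic equation in divergence form, and \cite[Chapter V]{LSU} applies.

We first record the effect of \eqref{eq:lift} on the energy and on the entropy.

\begin{proposition}\label{prop:liftbasic}
A smooth positive solution of \eqref{eq:lift} satisfies
\begin{gather}
\frac{d}{ds}\int\frac{h_x^2}{2}\,dx+\int h^{\frac1{12}}h_{xx}^2\,dx\leq0,\label{eq:liftenergy}\\
\frac{d}{ds}\int\sqrt h\,dx=\frac5{24}\int h^{-\frac{17}{12}}h_x^2\,dx+\frac\e2\int h^{-\frac7{12}}dx\geq\sqrt\e\,\log\frac{\max h}{\min h}.\label{eq:liftentropy}
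\end{gather}
\end{proposition}
\begin{proof}
Multiply \eqref{eq:lift} by $-h_{xx}$ and by $\frac12h^{-1/2}$, and integrate by parts. In the first case the source contributes $-\frac\e{12}\int h^{-13/12}h_x^2\,dx\leq 0$. For the last inequality, the sum of the two integrands in \eqref{eq:liftentropy} is at least $\frac12\sqrt\e\,|h_x|/h$, and $\int|h_x|/h\,dx\geq2\log(\max h/\min h)$.
\end{proof}

Next we show that $\E$ can grow only by a small multiple of the entropy gained.

\begin{proposition}\label{prop:liftE}
A smooth positive solution of \eqref{eq:lift} satisfies
\begin{equation}\label{eq:liftE}
\frac{d}{ds}\E(h)\leq C\e^4\int h^{-\frac7{12}}dx\leq C\e^3\frac{d}{ds}\int\sqrt h\,dx .
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{eq:der}, we now have $\psi=g^{-\frac{37}{20}}(y+0.8p^2)+\frac59\e g^{-\frac{39}{20}}$. With $\nu:=0.35$, Lemma \ref{lem:variation} gives
\begin{equation}\label{eq:split}
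\frac{d}{ds}\E=-2\int g^\nu(y+0.8p^2)W\,d\tau-\frac{10}9\,\e\int g^{\frac14}W\,d\tau .
\end{equation}
Let $Z:=w^2+p^2z^2+y^4+p^8$. We claim that
\begin{equation}\label{eq:claim}
\int g^\nu(y+0.8p^2)W\,d\tau\geq c\int g^\nu Z\,d\tau .
\end{equation}

By Appendix \ref{app:eight}, the left-hand side of \eqref{eq:claim} equals $\int g^\nu L\,d\tau$, where
\begin{equation}\label{eq:L}
\begin{aligned}
L={}&w^2-8.65\,yz^2-3.265\,p^2z^2+(1.7858\ldots)y^4+(21.4243\ldots)p^2y^3\\
&+(46.8342\ldots)p^4y^2+(6.5149\ldots)p^8 .
\end{aligned}
\end{equation}
We treat the two signs of $y$ separately. On the set $\{\pm y\geq0\}$ we have $L\geq L_\pm$, where
\[
L_\pm:=w^2-8.65\,yz^2-3.3\,p^2z^2+1.7\,y^4+\lambda\,p^2y^3+46.8\,p^4y^2+6.5\,p^8 .
\]
We also define
\[
V_\pm:=1.35\,pz^2+2z(qy^2+3.3p^2y)+\beta_1py^3+\beta_2p^3y^2+\beta_3p^5y+1.2\,p^7 .
\]
The parameters in these two formulas are
\[
(\lambda,q,\beta_1,\beta_2,\beta_3)=
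\begin{cases}(21.4,\ 2.6,\ 5.4,\ 13.3,\ 2)&\text{for the sign }+,\\
(21.5,\ 0,\ -1,\ -6.7,\ 0)&\text{for the sign }-.\end{cases}
\]
The polynomial $V_+-V_-$ is divisible by $y$. Since $\int y\,d\tau=0$, the set $\{y<0\}$ is a countable union of arcs at whose endpoints $y=0$. Hence $\int_{\{y<0\}}(g^\nu(V_+-V_-))'\,d\tau=0$, and \eqref{eq:rules} yields
\begin{equation}\label{eq:twosides}
\int g^\nu L\,d\tau\geq\int_{\{y\geq0\}}g^\nu(L_++D_\nu V_+)\,d\tau+\int_{\{y<0\}}g^\nu(L_-+D_\nu V_-)\,d\tau .
\end{equation}
Completing the square in $w$, we find
\[
L_\pm+D_\nu V_\pm=(w+1.35pz+qy^2+3.3p^2y)^2+\mathcal Az^2+p\,\mathcal Bz+\mathcal C,
\]
with
\begin{align*}
\mathcal A&=(4q-7.3)y+1.95p^2,\\
\mathcal B&=(13.2+3\beta_1-2q)y^2+(2\beta_2-6.6)p^2y+\beta_3p^4,\\
\mathcal C&=(1.7+\beta_1-q^2)y^4+(\lambda+3\beta_2+0.35\beta_1-6.6q)p^2y^3\\
&\quad+(35.91+5\beta_3+0.35\beta_2)p^4y^2+(8.4+0.35\beta_3)p^6y+6.92p^8 .
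\end{align*}
These polynomials and $\Delta:=4\mathcal{AC}-p^2\mathcal B^2$ are homogeneous in $(y,p^2)$. We may therefore normalize $p^2=1$ and $y=\pm\xi$ with $\xi\geq0$. For the sign $+$,
\begin{gather*}
\mathcal A=3.1\xi+1.95,\qquad \mathcal B=24.2\xi^2+20\xi+2,\\
\mathcal C=0.34\xi^4+46.03\xi^3+50.565\xi^2+9.1\xi+6.92,\\
\Delta=\xi^3(4.216\xi^2-12.216\xi+18.04)+10.447\xi^2+76.788\xi+49.976 .
\end{gather*}
For the sign $-$,
\begin{gather*}
\mathcal A=7.3\xi+1.95,\qquad \mathcal B=10.2\xi^2+20\xi,\\
\mathcal C=0.7\xi^4-1.05\xi^3+33.565\xi^2-8.4\xi+6.92,\\
\Delta=\xi^3(20.44\xi^2-129.24\xi+210)+\xi(353.908\xi^2-383.473\xi+136.544)+53.976 .
\end{gather*}
The three quadratics in parentheses have negative discriminant. Thus, on each of the two sets, $\mathcal A$ is comparable to $|y|+p^2$ and $\Delta\geq c(|y|+p^2)^5$. Where $\mathcal A>0$ we get
\[
\mathcal Az^2+p\,\mathcal Bz+\mathcal C=\mathcal A\Big(z+\frac{p\,\mathcal B}{2\mathcal A}\Big)^2+\frac{\Delta}{4\mathcal A}\geq c\,(p^2z^2+y^4+p^8),
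\]
and the resulting inequality is trivial where $p=y=0$. It follows that $L_\pm+D_\nu V_\pm\geq cZ$ on $\{\pm y\geq0\}$. Together with \eqref{eq:twosides}, this proves \eqref{eq:claim}.

It remains to estimate the last term of \eqref{eq:split}. By \eqref{eq:rules}, under the weight $g^{1/4}$ we may replace $r$ by $-\frac14pv$, then $pv$ by $-yw-\frac14p^2w$, and $z^2$ by $-yw-\frac14pyz$. Every monomial left in $W$ is bounded by $CZ^{3/4}$. For any $\eta>0$, Young's inequality then gives
\[
\e\Big|\int g^{\frac14}W\,d\tau\Big|\leq C\e\int(g^\nu Z)^{\frac34}g^{-\frac1{80}}\,d\tau
\leq\eta\int g^\nu Z\,d\tau+C\eta^{-3}\e^4\int g^{-\frac1{20}}\,d\tau .
\]
Since $g^{-1/20}d\tau=h^{-7/12}dx$, choosing $\eta$ small proves the first inequality in \eqref{eq:liftE}. The second follows from \eqref{eq:liftentropy}.
\end{proof}

We can now define the approximate solutions. Take a smooth positive datum $\bar h$ and a number $\delta$ with $0<2\delta<\min\bar h$. We solve \eqref{eq:tfe} until the first time $t_1$ at which $\min h=\delta$. Starting from $h(t_1-)$, we run \eqref{eq:lift} until the minimum equals $2\delta$, and we call the result $h(t_1)$. We then restart \eqref{eq:tfe} at time $t_1$ from $h(t_1)$, and we repeat the procedure. This produces jump times $t_1<t_2<\dots$. If at some stage the level $\delta$ is not reached, the current solution is global by Theorem \ref{teo:classical}.

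\begin{proposition}\label{prop:scheme}
Let $M=\int\bar h\,dx$ and $0<\e<\min\{1,M/2\}$. If $\delta$ is small enough, the function $h$ just constructed is defined for all $t\geq0$ and has finitely many jumps in each bounded interval. Moreover,
\begin{gather}
\frac12\|h_x(T)\|_2^2+\int_0^T\!\!\int h\,h_{xxx}^2\,dxdt\leq\frac12\|\bar h_x\|_2^2\qquad\text{for all }T>0,\label{eq:s1}\\
\sum_i\|h(t_i)-h(t_i-)\|_1\leq\e,\label{eq:s2}\\
\sum_i\big(\E(h(t_i))-\E(h(t_i-))\big)_+\leq C\e^3\sqrt M .\label{eq:s3}
\end{gather}
\end{proposition}
\begin{proof}
Set $A:=\|\bar h_x\|_2$ and $H:=2M+A$, and assume $4\delta<M$. As long as the construction runs, \eqref{eq:s1} follows from \eqref{eq:energy} and \eqref{eq:liftenergy}.

At any point of the construction, let $\sigma$ be the total auxiliary time used so far. Let $\Lambda:=\int\|h_s\|_1\,ds$, where the integral is taken over that time. The quantity $\Lambda$ starts from zero and varies continuously.

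Suppose that $\Lambda\leq\e$. Then the mass has stayed in $[M/2,2M]$, so that
\[
M/2\leq\max h\leq H,\qquad \int\sqrt h\,dx\leq\sqrt{2M}.
\]
Both flows increase $\int\sqrt h\,dx$, by \eqref{eq:entropy} and \eqref{eq:liftentropy}. During each lifting we have $\min h\leq2\delta$. Hence \eqref{eq:liftentropy} gives
\[
\sigma\leq\frac{\sqrt{2M}}{\sqrt\e\,\log(M/4\delta)},\qquad \e\iint h^{-\frac7{12}}dxds\leq2\sqrt{2M}.
\]
By \eqref{eq:liftenergy} we also have $\iint h^{1/12}h_{xx}^2\,dxds\leq A^2$. H\"older's inequality, applied to the two terms of \eqref{eq:lift}, yields
\[
\Lambda\leq A\,\big(H^{\frac1{12}}\sigma\big)^{\frac12}+(\e\sigma)^{\frac67}\big(2\sqrt{2M}\big)^{\frac17}.
\]
We choose $\delta$ so small that the right-hand side is less than $\e/2$. Then $\Lambda$ never reaches $\e$. This proves \eqref{eq:s2}, and \eqref{eq:s3} follows from \eqref{eq:liftE}.

Finally, between two consecutive jumps the minimum falls from $2\delta$ to $\delta$. We apply \eqref{eq:int1} with $d=h(t_{i+1}-)-h(t_i)$, $U=-\int_{t_i}^{t_{i+1}}hh_{xxx}\,dt$ and $R=0$. By \eqref{eq:s1},
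\[
\delta\leq CA\big(\ell^{\frac12}+\ell^{-\frac32}H^{\frac12}(t_{i+1}-t_i)^{\frac12}\big),\qquad 0<\ell\leq1 .
\]
Taking $\ell$ small, we see that $t_{i+1}-t_i$ is bounded below independently of $i$. Thus the jump times do not accumulate.
\end{proof}

\section{Proof of the main result}\label{sec:proof}
Let $h_0$ and $M$ be as in Theorem \ref{teo:main}, and set $A:=\|\partial_xh_0\|_2$ and $H:=2M+A$. For $0<\e<\min\{1,M/2\}$, let $\chi_\e\geq0$ be a mollifier and put
\[
h_0^\e:=(1-\e)\,\chi_\e*h_0+\e M .
\]
These functions are smooth and positive, have mass $M$, satisfy $\|\partial_xh_0^\e\|_2\leq A$, and converge uniformly to $h_0$. Let $h^\e$ be given by Proposition \ref{prop:scheme} with $\bar h=h_0^\e$.

\subsection{Uniform bounds}
By \eqref{eq:s1} and \eqref{eq:s2}, for all $t\geq0$,
\begin{equation}\label{eq:ub1}
\int h^\e(t)\,dx\leq2M,\qquad h^\e\leq H,\qquad \|h_x^\e(t)\|_2^2+2\int_0^t\!\!\int h^\e(h^\e_{xxx})^2\leq A^2 .
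\end{equation}

\begin{lemma}\label{lem:smoothing}
For every $t>0$,
\begin{equation}\label{eq:ub2}
\E(h^\e(t))\leq CM^{\frac{11}5}t^{-\frac95}+M^4+C\e^3\sqrt M .
\end{equation}
\end{lemma}
\begin{proof}
Let $Y(t)$ be $\E(h^\e(t))$ minus the sum of its upward jumps in $[0,t]$. Then $Y\leq\E(h^\e)$, and $Y$ is nonincreasing by Theorem \ref{teo:lyap}. Suppose that $Y(t)>M^4$. Then $Y>M^4$ on $[0,t]$, and Corollary \ref{cor:ode} gives
\[
\frac{d}{dt}Y^{-\frac59}\geq cM^{-\frac{11}9}
\]
between the jumps. At a jump, $Y^{-5/9}$ does not decrease. Hence $Y(t)\leq CM^{11/5}t^{-9/5}$. We conclude by \eqref{eq:s3}.
\end{proof}

\subsection{Convergence of the approximations}

\begin{lemma}\label{lem:conv}
Along a sequence $\e\to0$, the functions $h^\e$ converge locally uniformly on $[0,\infty)\times\T$ to a global weak solution $h$ of \eqref{eq:tfe}-\eqref{eq:id}.
\end{lemma}
\begin{proof}
Let $J^\e:=h^\e h^\e_{xxx}$. By \eqref{eq:ub1}, $J^\e$ is bounded in $L^2((0,\infty)\times\T)$. For $t<t'$ we have
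\[
h^\e(t')-h^\e(t)=-\partial_x\int_t^{t'}J^\e+R,
\]
where $R$ is the sum of the jumps in $(t,t']$, so that $\|R\|_1\leq\e$. By \eqref{eq:int1}, for all $0<\ell\leq1$,
\begin{equation}\label{eq:equi}
\|h^\e(t')-h^\e(t)\|_\infty\leq C\big(A\ell^{\frac12}+AH^{\frac12}\ell^{-\frac32}(t'-t)^{\frac12}+\e\ell^{-1}\big).
\end{equation}
By the $H^1$ bound, we can choose a sequence along which $h^\e(t)$ converges uniformly for every rational $t\geq 0$. Estimate \eqref{eq:equi} then shows that $h^\e$ converges locally uniformly on $[0,\infty)\times\T$ to a continuous function $h\geq0$, with $h(0)=h_0$.

On each compact subset of $P$, the functions $h^\e$ are eventually bounded below by a positive constant. Hence $h^\e_{xxx}\rightharpoonup h_{xxx}$ in $L^2_{\rm loc}(P)$. Items (1) and (2) of Definition \ref{def:weak} follow from \eqref{eq:ub1} by lower semicontinuity.

For $T,\eta>0$ and small $\e$, we have $\iint_{\{h\leq\eta,\,t<T\}}|J^\e|^2\leq\eta A^2$. Therefore $J^\e$ converges weakly in $L^2$ to the function $J$ which equals $hh_{xxx}$ on $P$ and zero elsewhere. Finally, by \eqref{eq:s2}, every test function $\varphi$ satisfies
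\[
\Big|\iint\big(h^\e\varphi_t+J^\e\varphi_x\big)\,dxdt\Big|\leq\e\,\sup|\varphi| .
\]
Item (3) follows in the limit.
\end{proof}

\subsection{Proof of Theorem \ref{teo:main}}

\begin{proof}[Proof of Theorem \ref{teo:main}]
Let $h$ be the solution given by Lemma \ref{lem:conv}, and fix $t>0$. By \eqref{eq:ub2} and Lemma \ref{lem:pointwise}, $h^\e(t)$ is bounded in $C^{1,1/4}(\T)$. Hence it converges to $h(t)$ in $C^1(\T)$.

By Lemma \ref{lem:coercive}, $h^\e(t)$ also converges weakly in $H^3$ on each compact interval contained in $\{h(t)>0\}$. Thus
\[
\F(h(t))\leq\liminf_{\e\to0}\F(h^\e(t))\leq B(t).
\]
The bounds \eqref{eq:pointwise} pass to the limit as well, and this proves \eqref{eq:main1}. They also give
\[
\|h_x(t)\|_\infty^5\leq CB(t)\big(M+B(t)^{\frac19}M^{\frac59}\big)\leq C\big(M^3t^{-2}+M^5\big),
\]
which is \eqref{eq:main2}.

For almost every $t\geq t_0$, the flux satisfies $\|J(t)\|_2^2\leq\F(h(t))\leq B(t_0)$. Let $t_0\leq t<t'\leq t+1$ and $d:=h(t')-h(t)=-\partial_x\int_t^{t'}J$. By \eqref{eq:int2},
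\begin{equation}\label{eq:time}
\|d\|_\infty+\ell\,\|d_x\|_\infty\leq C\big(\ell^{\frac54}B(t_0)^{\frac14}+\ell^{-\frac32}B(t_0)^{\frac12}(t'-t)\big).
\end{equation}
The choice $\ell=(t'-t)^{4/11}$ gives the exponents $\frac5{11}$ and $\frac1{11}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pinch}]
By Theorem \ref{teo:lyap} and Lemma \ref{lem:pointwise}, the bounds \eqref{eq:main1} hold on $[0,T)$ with $C\E(h(0))$ in place of $B$. Hence so does \eqref{eq:time}. It follows that $h$ and $h_x$ extend to $t=T$ with the same H\"older bounds. If $h(T,x_0)=0$, then $h_x(T,x_0)=0$. This gives $h(T,x)\leq K|x-x_0|^{5/4}$, and the H\"older continuity in time completes the proof.
\end{proof}

\appendix
\section{The integrations by parts}\label{app}

\subsection{The coefficients in Proposition \ref{prop:sos}}\label{app:ten}
Here $U\equiv X$ means $\int U\,d\tau=X$. Each of the following formulas comes from one integration by parts in the highest derivative, together with the formulas before it:
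\begin{gather*}
p^8y\equiv0,\quad p^7z\equiv-7K_{10},\quad p^5yz\equiv-\tfrac52K_9,\quad p^3y^2z\equiv-K_8,\quad py^3z\equiv-\tfrac14K_7,\\
p^6w\equiv15K_9,\quad p^4yw\equiv4K_8-K_6,\quad p^2y^2w\equiv\tfrac12K_7-2K_5,\quad y^3w\equiv-3K_4,\\
p^3zw\equiv-\tfrac32K_5,\quad pyzw\equiv-\tfrac12(K_3+K_4),\quad z^2w\equiv0,\\
p^5v\equiv5K_6-20K_8,\quad p^3yv\equiv\tfrac{15}2K_5-\tfrac32K_7,\quad py^2v\equiv K_3+4K_4,\\
p^2zv\equiv K_3+K_4-K_2,\quad yzv\equiv-K_1,\quad pwv\equiv-\tfrac12K_1,\\
p^4r\equiv6K_7-30K_5,\quad p^2yr\equiv K_2-3K_3-9K_4,\\
y^2r\equiv2K_1,\quad pzr\equiv\tfrac32K_1,\quad wr\equiv-K_0 .
\end{gather*}
With $N$ as in \eqref{eq:N}, they give
\begin{align*}
Nr&\equiv-K_0+5.8K_1+0.36K_2-1.08K_3-3.24K_4+2.88K_5-0.576K_7,\\
Npv&\equiv-0.5K_1-2K_2+3.4K_3+7.6K_4+2.7K_5-0.48K_6-0.54K_7+1.92K_8,\\
Nyw&\equiv K_1-K_3-5.2K_4-0.72K_5+0.096K_6+0.18K_7-0.384K_8,\\
Nz^2&\equiv2K_3+1.4K_4+0.36K_5-0.096K_6,\\
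Np^2w&\equiv K_2-5.8K_5-0.36K_6+0.7K_7+1.44K_8-1.44K_9,\\
Npyz&\equiv-0.5K_3-0.5K_4+2K_5-0.35K_7-0.36K_8+0.24K_9,\\
Ny^3&\equiv-3K_4+0.9K_7+0.36K_8-0.096K_9,\\
Np^3z&\equiv-1.5K_5+2K_6-1.4K_8-0.9K_9+0.672K_{10},\\
Np^2y^2&\equiv-2K_5+0.5K_7-0.6K_8+0.36K_9-0.096K_{10},\\
Np^4y&\equiv-K_6+4K_8-3.6K_9+0.36K_{10},\\
Np^6&\equiv15K_9-12.6K_{10}-0.096K_{11}.
\end{align*}
Summing these with the coefficients of \eqref{eq:W} and changing sign gives the $a_i$.

For the $b_i$, let $(Y_1,\dots,Y_6):=(pw,yz,p^2z,py^2,p^3y,p^5)$. Write \eqref{eq:squares} as $\Sigma_0=v+\sum q_jY_j$ and $\Sigma_1=\sum\rho_jY_j$, and put $G_{jk}:=q_jq_k+\rho_j\rho_k$. The same formulas give
\begin{align*}
b_0&=1,& b_6&=10q_6-2G_{15}+G_{33},\\
b_1&=-q_1-2q_2,& b_7&=-3q_5+G_{14}-\tfrac12G_{24},\\
b_2&=G_{11}-2q_3,& b_8&=-40q_6+8G_{15}-2G_{25}-2G_{34}+G_{44},\\
b_3&=2q_3+2q_4-G_{12},& b_9&=30G_{16}-5G_{26}-5G_{35}+2G_{45},\\
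b_4&=2q_3+8q_4-G_{12}+G_{22},& b_{10}&=-14G_{36}+2G_{46}+G_{55},\\
b_5&=15q_5-3G_{13}-4G_{14}+2G_{23},& b_{11}&=G_{66}.
\end{align*}

\subsection{The coefficients in \eqref{eq:L}}\label{app:eight}
Now $U\equiv X$ means $\int g^\nu U\,d\tau=X$. Let $I_1,\dots,I_7$ be the integrals in $g^\nu d\tau$ of
\[
w^2,\quad yz^2,\quad p^2z^2,\quad y^4,\quad p^2y^3,\quad p^4y^2,\quad p^8 .
\]
Repeated use of \eqref{eq:rules} gives
\begin{gather*}
p^6y\equiv-\tfrac\nu7I_7,\qquad p^5z\equiv-5I_6+\tfrac{\nu^2}7I_7,\qquad p^3yz\equiv-\tfrac32I_5-\tfrac\nu2I_6,\\
py^2z\equiv-\tfrac13I_4-\tfrac\nu3I_5,\qquad p^4w\equiv6I_5+7\nu I_6-\tfrac{\nu^3}7I_7,\qquad pzw\equiv-\tfrac12I_2-\tfrac\nu2I_3,\\
p^2yw\equiv-I_3+\tfrac23I_4+\tfrac{13}6\nu I_5+\tfrac{\nu^2}2I_6,\qquad y^2w\equiv-2I_2+\tfrac\nu3I_4+\tfrac{\nu^2}3I_5,\\
p^3v\equiv3I_3-2I_4-\tfrac{25}2\nu I_5-\tfrac{17}2\nu^2I_6+\tfrac{\nu^4}7I_7,\\
pyv\equiv\tfrac52I_2+\tfrac32\nu I_3-\nu I_4-\tfrac52\nu^2I_5-\tfrac{\nu^3}2I_6,\\
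p^2r\equiv-5I_2-6\nu I_3+4\nu I_4+\tfrac{35}2\nu^2I_5+\tfrac{19}2\nu^3I_6-\tfrac{\nu^5}7I_7,\\
yr\equiv I_1-3\nu I_2-2\nu^2I_3+\nu^2I_4+\tfrac52\nu^3I_5+\tfrac{\nu^4}2I_6 .
\end{gather*}
For $\nu=0.35$ we obtain from \eqref{eq:W}
\begin{align*}
yW&\equiv I_1-4.65I_2-9.425I_3+3.9725I_4+8.0466875I_5+63.703403125I_6-0.6I_7,\\
p^2W&\equiv-5I_2+7.7I_3-\tfrac{41}{15}I_4+\tfrac{40133}{2400}I_5-21.0864375I_6+8.8936596875I_7 .
\end{align*}
Adding $0.8$ times the second line to the first gives \eqref{eq:L}.

\end{document}
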